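\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ko}{\mathcal O}
\newcommand{\kj}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mt}{mt}
\DeclareMathOperator{\codim}{codim}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\begin{document}

\title[The optimal coefficient for prescribed singularities]{The Optimal Coefficient for the Existence of Curves with Prescribed Topological Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

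\begin{abstract}
Let $D$ be a large ample divisor on a smooth projective surface. We prove that, for every $\alpha<\frac12$, the inequality $\sum\mu(S_i)\le\alpha D^2$ suffices for the existence of an irreducible curve in $|D|$ which has singular points of the topological types $S_1,\dots,S_r$ and lies in a T-smooth family. The types are arbitrary and may grow with $D$; on fibred surfaces their multiplicities have to be bounded in terms of the fibre degree. In the plane the statement is false for $\alpha=\frac12$, and the best coefficient known before was $\frac19$. For multiplicities which are small compared with $\sqrt{D^2}$ we obtain the same coefficient for analytic types, with the expected codimension plus one in place of $\mu$. The main tool is a Horace method for non-linear conditions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent\textbf{General Assumptions and Notations.}
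We work over $\C$. By $\Sigma$ we denote a smooth projective surface, by $L$ a very ample divisor on it, and by $\mathcal C\subset N^1(\Sigma)_{\mathbb R}$ a closed cone whose non-zero elements are ample. An irreducible curve $B$ with $B^2=0$ which moves in an algebraic family is called a \emph{fibre}.

Let $R=\C\{x,y\}$, with maximal ideal $\m$. A singularity type $S$ has multiplicity $\mt(S)$, Milnor number $\mu(S)$ and delta invariant $\delta(S)$. For a germ $f$ of type $S$ we write $I'(f)$ for the equisingularity ideal if $S$ is a topological type, and for $(f,f_x,f_y)$ if $S$ is an analytic type. Its colength $\tau'(S)$ satisfies $\delta\le\tau'\le\mu$. For a topological type $\mu-\tau'$ is the modality, which is positive unless $S$ is simple. See \cite{GLS18,GS20} for these facts.

Suppose that $F\in H^0(\Sigma,D)$ has singular points $z_i$ of types $S_i$, and possibly others. We say that $F$ \emph{carries} $S_1,\dots,S_r$ if $H^0(\Sigma,D)\to\bigoplus_i\ko_{\Sigma,z_i}/I'(F)$ is surjective. We say that $|D|$ \emph{realises} these types if they are carried by an irreducible reduced curve without further singular points. The equisingular family is then T-smooth at this curve, that is, smooth of codimension $\sum\tau'(S_i)$ in $|D|$.

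For clusters of infinitely near points we follow \cite{Cas00}. A weighted cluster $\Gamma=(\gamma_q)$ defines a blow up $\pi:X\to\Sigma$, the divisor $Z=\sum\gamma_qE_q$, where the $E_q$ are total transforms, and the ideal sheaf $\kj_\Gamma=\pi_*\ko_X(-Z)$. If $\Gamma$ is consistent, then $\kj_\Gamma\ko_X=\ko_X(-Z)$. We omit $\pi^*$.

\medskip
The genus formula bounds the total Milnor number of an irreducible curve in $|D|$ by roughly $D^2$. Greuel, Lossen and Shustin \cite{GLS98} showed that in the plane a bound of the same order is sufficient for existence, and Lossen \cite{Los99} raised their coefficient to $\frac1{46}$. Keilen and Tyomkin \cite{KT02} extended this to all surfaces. Their coefficient lies between $\frac5{414}$ and $\frac1{58}$, depending on the types, and they need an additional hypothesis on fibres. Shustin \cite{Shu04} improved both results and included analytic types. In the plane his condition is $\sum\mu(S_i)\le\frac19(d^2-2d+3)$, and $\frac19$ is the best published coefficient for arbitrary types of which we know; see the survey \cite{GS20}. For fixed simple types, Shustin and Westenberger \cite{SW04} reached $\frac12$. We show that $\frac12$ is the right coefficient for all topological types at once.

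\begin{theorem}\label{thm:main}
For $0<\alpha<\frac12$ there is a constant $c=c(\Sigma,\mathcal C,\alpha)$ with the following property. Let $D\in\mathcal C$ be a divisor with $D^2\ge c$, and let $S_1,\dots,S_r$ be topological types such that
\begin{align}
&\textstyle\sum_{i=1}^r\mu(S_i)\le\alpha D^2,\quad\text{and}\label{eq:mu}\\
&\mt(S_i)\le\alpha\,D.B\quad\text{for all $i$ and all fibres $B$.}\label{eq:fibre}
\end{align}
Then $|D|$ realises $S_1,\dots,S_r$.
\end{theorem}

\begin{theorem}\label{thm:small}
For $0<\alpha<\frac12$ there is an $\eta=\eta(\Sigma,\mathcal C,\alpha)>0$ with the following property. Let $D\in\mathcal C$ be a divisor, and let $S_1,\dots,S_r$, $r\ge1$, be topological or analytic types such that
\[
\textstyle\sum_{i=1}^r\big(\tau'(S_i)+1\big)\le\alpha D^2
\qquad\text{and}\qquad\mt(S_i)\le\eta\sqrt{D^2}\ \text{ for all }i.
\]
Then $|D|$ realises $S_1,\dots,S_r$.
\end{theorem}

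Both theorems fail on every surface for $\alpha>\frac12$. In the plane Theorem \ref{thm:main} fails for $\alpha=\frac12$, even if T-smoothness is not required. Unlike the conditions of \cite{KT02,Shu04}, ours are asymptotic: we do not compute $c$ and $\eta$.

The earlier general results replace an equisingular stratum by an ideal contained in it. For $A_k$ this imposes about $\frac32k$ conditions instead of $k$, so it cannot lead to the coefficient $\frac12$. We therefore extend the Horace method of Hirschowitz \cite{Hir85} to varieties whose \emph{tangent spaces} are ideals. This is done in Sections \ref{sec:cond} and \ref{sec:horace}, and Section \ref{sec:small} deduces Theorem \ref{thm:small}. Points of large multiplicity are brought into a normal form in Section \ref{sec:normal}. They are then built up along auxiliary singular curves, which are provided by the vanishing theorem of Section \ref{sec:van}. Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}, and Section \ref{sec:ex} gives examples and discusses sharpness.

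\section{Non-linear Conditions}\label{sec:cond}

Let $M$ be a finite-dimensional vector space. For a subvariety $W\subset M$ let $\Lambda(W)\subset M\times M^*$ be the closure of the conormal bundle of its smooth part. We use two classical facts; see \cite{LT88} and \cite[\S2]{CK20}.
\begin{enumerate}
\item[(C1)] If $\rho$ is a holomorphic map from a manifold to $W$, then at a general point $v$ all covectors in $\Lambda(W)_{\rho(v)}$ vanish on the image of $d\rho$.
\item[(C2)] Let $X_t\subset M$, $t\ne0$, be an algebraic family of varieties of pure codimension $c$. The limit of $\Lambda(X_t)$ for $t\to0$ is a finite union $\bigcup\Lambda(Y_i)$ with $Y_i$ irreducible.
\end{enumerate}
We call the $Y_i$ the \emph{limit strata}. Their union is the limit $X_0$, which has pure codimension $c$.

A holomorphic map $\rho:V\to M$ from a manifold is \emph{transversal} to $W$ at $v$ if $\rho(v)\in W$ and no non-zero covector in $\Lambda(W)_{\rho(v)}$ vanishes on the image of $d\rho$. This is an open property on $\rho^{-1}(W)$. Each fibre of $\Lambda(W)$ contains a vector space of dimension $\codim W$, so by (C1) it implies that $\rho^{-1}(W)$ has codimension $\codim W$ at $v$.

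\begin{lemma}\label{lem:persist}
In the situation of \textup{(C2)} let $\rho_t:V\to M$ be a holomorphic family of maps. Suppose that $\rho_0$ is transversal at $v$ to a component of $X_0$, and that $\rho_0(v)$ lies on no other limit stratum. Then for small $t\ne0$ the map $\rho_t$ is transversal to $X_t$ at some point near $v$.
\end{lemma}

\begin{proof}
At $(v,0)$ the set $\{(v',t)\mid\rho_t(v')\in X_t\}$ has codimension at most $c$ in $V\times\C$, whereas its fibre over $0$ has codimension $c+1$. So it contains nearby points for all small $t$. If transversality failed along a sequence of these, a limit of covectors of norm one would contradict the hypothesis.
\end{proof}

\begin{definition}
Let $M$ be an $R$-module of finite length. A subvariety of $M$ is \emph{modular} if its tangent spaces at smooth points are submodules. A \emph{condition} is an irreducible closed modular cone $W\subset R/(x^N,y^N)$. We identify it with its preimage in $R$ and always take $N$ large.
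\end{definition}

Ideals of finite colength are conditions. For a condition $W$ and $a\in R$ the vector field $f\mapsto af$ is tangent to $W$. Hence $W$ is stable under multiplication by units and, being closed, by all of $R$. In particular $W=R$ or $W\subset\m$.

\begin{lemma}\label{lem:modular}
\begin{enumerate}
\item[(a)] The limit strata of a family of modular varieties are modular, even if the module structure varies algebraically with $t\in\C$.
\item[(b)] The components of an intersection of modular varieties are modular.
\item[(c)] If $W'\subset W$ are conditions, then $\Lambda(W)_f\subset\Lambda(W')_f$ for all $f\in W'$ outside finitely many proper subconditions of $W'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A variety is modular if and only if its conormal variety is stable under the action of the units of $R$ on covectors. This passes to the limit, and to each component of the limit because the group is connected.

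(b) By generic smoothness, the closure of the image of a modular variety under an $R$-linear map is modular. Apply (a) to $\{(f,(f-g)/t)\mid f\in W_1,\,g\in W_2\}\subset M\oplus M$. The first projection maps the limit onto $W_1\cap W_2$.

(c) The second fundamental form $\mathrm{II}(u,v)=\partial_uv \bmod T_fW$ is symmetric and $R$-linear in $v$, hence $R$-bilinear. The tangent space of the conormal bundle at $(f,\xi)$ consists of the pairs $(u,\zeta)$ with $u\in T_fW$ and $\zeta|_{T_fW}=-\xi\circ\mathrm{II}(u,\cdot)$. So $\Lambda(W)$ is itself modular in $M\oplus M^*$. By (b), the components of $\Lambda(W)\cap(W'\times M^*)$ project onto subconditions of $W'$. Those which project onto $W'$ lie in $\Lambda(W')$ by (C1).
\end{proof}

Let $W(S)\subset R$ be the closure of the set of germs of type $S$. The latter set is smooth and irreducible, and its tangent space at $f$ is an ideal of colength $\tau'(S)+2$ which together with $f_x,f_y$ spans $I'(f)$; see \cite{GLS18}. Thus $W(S)$ is a condition. Rescaling general coordinates shows that $x^{\mt(S)}\in W(S)$.

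\begin{lemma}\label{lem:boundary}
The germs in $W(S)$ which are not of type $S$ lie in finitely many proper subconditions.
\end{lemma}

\begin{proof}
Let $S$ be topological. Since $\mu$-constant families of plane curve germs are equisingular, the germs in question are those with $\mu>\mu(S)$. The closed set $\{\mu>\mu(S)\}\subset R$ has finitely many components, each of the form $W(S')$, and Lemma \ref{lem:modular}(b) applies.

Let $S$ be analytic. The unipotent radical $U$ of the contact group acts on the orbit with tangent spaces $\m\cdot T_fW(S)$. The ideal of the boundary of the orbit contains a homogeneous $U$-invariant function $g\ne0$ on $W(S)$. The general tangent spaces of the level sets $\{g=t\}$, $t\neq0$, lie between $\m T_fW(S)$ and $T_fW(S)$, so they are ideals. By Lemma \ref{lem:modular}(a) the components of $\{g=0\}$ are conditions.
\end{proof}

A \emph{frame} on a smooth projective surface $X$ is a point with local coordinates. Let conditions $W_i$ be given in frames at distinct points. A section $F\in H^0(X,D)$ is a \emph{solution} if the map $\rho$ which assigns to a section its jets in these frames is transversal to $\prod W_i$ at $F$. A frame in which $F$ has a singular point of type $S$ and $W_i=W(S)$ may be declared \emph{free}. This means that its translations are counted among the variables of $\rho$. Thus a section which carries $S_1,\dots,S_r$ is the same as a solution in free frames. By Lemma \ref{lem:persist}, solutions survive small motions of the frames.

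A solution is \emph{general} if its $i$-th germ avoids a prescribed finite union $B_i$ of proper subconditions of $W_i$. The phrase ``a general solution of one problem yields a general solution of another'' means that for every choice of the $B_i$ in the second problem there is a choice in the first, depending only on the local data, for which this is true. We only use finite chains of such implications which are fixed in advance, so all the $B_i$ can be chosen at the outset. By Lemma \ref{lem:boundary}, a general solution of the conditions $W(S_i)$ carries the $S_i$.

\begin{lemma}\label{lem:basic}
Let $d$ be large.
\begin{enumerate}
\item[(a)] If $W_i'\subset W_i$, then a general solution of the $W_i'$ yields one of the $W_i$.
\item[(b)] If $dL$ has a solution in fixed frames whose germs are smooth points of the $W_i$, then $(d+1)L$ has a general solution.
\item[(c)] If a section of $dL$ carries $S_1,\dots,S_r$ and $D-(d+2)L$ is base point free, then $|D|$ realises $S_1,\dots,S_r$.
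\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:modular}(b) we may avoid the components of $B_i$ which do not contain $W_i'$. By Lemma \ref{lem:modular}(c) we may assume that $\rho$ is transversal to $\prod W_i$, and also to each product in which one $W_i$ is replaced by a remaining component of $B_i$. The preimages of the latter products have smaller dimension.

(b) Let $\kj$ be the ideal sheaf given by the tangent spaces of the $W_i$. Then $H^1(\kj(dL))=0=H^2(\kj((d-1)L))$, so $\kj((d+1)L)$ is globally generated by Castelnuovo--Mumford regularity. Multiply the solution by a general section of $L$. The nearby solutions form a manifold $V$ whose tangent spaces generate the corresponding ideal sheaves. If the $i$-th germs of all members of $V$ lay in a proper subcondition of $W_i$, then by (C1) a general tangent space of $V$ would map into an ideal of colength greater than $\codim W_i$. This is a contradiction.

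(c) Form $V$ in the same way, now with free frames. If a general $F\in V$ had a further singular point $p(F)$, then differentiating $F(p(F))=0$ would show that all of $T_FV$ vanishes at $p(F)$. This contradicts global generation. So we get a reduced curve $C\in|(d+1)L|$ without further singular points. Add a general member $C'$ of the very ample system $|D-(d+1)L|$ and repeat the argument. All nodes in $C\cap C'$ are smoothed, and $C'$ meets each component of $C$. Hence the resulting curve is irreducible.
\end{proof}

\begin{remark}\label{rem:reduce}
Let $\alpha<\alpha'<\frac12$. By compactness there are finitely many very ample divisors such that every $D\in\mathcal C$ with $D^2$ large admits one of them, $L$, and an integer $d$ for which $D-(d+2)L$ is base point free and $dL-\sqrt{\alpha/\alpha'}\,D$ is ample. The hypotheses of either theorem for $(D,\alpha)$ imply those for $(dL,\alpha')$, after adjusting $\eta$. It therefore suffices to treat $D=dL$ with $L$ fixed and $d\gg0$, and to find a section of $d'L$, for some $d'\le d$, which carries the types.
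\end{remark}

\section{The Horace Lemma}\label{sec:horace}

Put $M=R/(x^N,y^N)$ and $A=\C[y]/(y^N)$. For a condition $W\subset M$ consider the family
\begin{equation}\label{eq:family}
X_t=\{(g,f)\in A\oplus M\mid tg+xf\in W\}.
\end{equation}

\begin{lemma}\label{lem:product}
Each limit stratum of \eqref{eq:family} has the form $(y^e)\times W'$, where $W'$ is a condition.
\end{lemma}

\begin{proof}
Let $y$ act diagonally and $x$ by $(g,f)\mapsto(0,tg+xf)$. Then $X_t$ is modular, so a limit stratum $Y$ is modular for $t=0$. Rescaling $g$ only reparametrises the family, so $Y$ is stable under rescaling $g$ and $f$ separately. Its image $W'\subset M$ is therefore a condition. A general fibre of $Y\to W'$ is a cone in $A$ whose general tangent spaces are ideals, and hence equal to one ideal $(y^e)$. A smooth point of a cone lies in its own tangent space, so the fibre is $(y^e)$.
\end{proof}

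If $(y^e)\times W'$ is a component of $X_0$, we call $W'$ a \emph{residue} of $W$ with \emph{trace} $e$. Then $e+\codim W'=\codim W$. Let $a(W)$ be the least order of $f(0,y)$ for $f\in W$.

\begin{lemma}\label{lem:residue}
\begin{enumerate}
\item[(a)] If $x^m\in W$ and $m\ge1$, then some residue contains $x^{m-1}$. Hence there is a chain of $m$ successive residues which ends with $R$.
\item[(b)] There is a residue $W'\supset W$ with trace $a(W)$. In particular $a(W')\le a(W)$.
\item[(c)] If $W+\fa=W$ for an ideal $\fa$, then $W'+(\fa:x)=W'$ for every residue $W'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) note that $(0,x^{m-1})\in X_t$. For (b) let $f\in W$. Then $(t+x)f\in W$, which gives $(f(0,y),f)\in X_0$. These points form an irreducible set, and we take a component containing it. Its trace is $a(W)$, because $X_t\subset(y^{a(W)})\times M$. For (c) note that each $X_t$ is stable under translation by $0\oplus(\fa:x)$.
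\end{proof}

A frame lies \emph{along} a curve $G$ if $G$ is given in it by $x=0$.

\begin{lemma}[Horace Lemma]\label{lem:horace}
Let $G$ be a smooth irreducible curve on a smooth projective surface $X$. Let $W_i$ be conditions in fixed frames along $G$, with residues $W_i'$ and traces $e_i$. Further conditions may be given in frames off $G$. Suppose that $H^1(X,D)=0$ and
\begin{equation}\label{eq:horace}
\textstyle\sum e_i\le(D-K_X).G-2.
\end{equation}
Then $H^1(X,D+G)=0$. A general solution in $D$ of the $W_i'$ and the further conditions yields a general solution in $D+G$ of the $W_i$ and the further conditions, and the new solution does not vanish identically on $G$.
\end{lemma}

\begin{proof}
Let $p_i\in G$ be the centres of the frames. By \eqref{eq:horace} the divisor $(D+G)|_G-\sum e_ip_i$ has degree at least $2g(G)$, so it is non-special and base point free. Hence $H^1(D+G)=0$, the map $H^0(D+G)\to\bigoplus\C[y]/(y^{e_i})$ is surjective, and some $s_0\in H^0(D+G)$ has a non-zero restriction to $G$ of order exactly $e_i$ at each $p_i$.

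Let $\sigma$ be an equation of $G$, and consider $ts+\sigma s'$ for $(s,s')\in H^0(D+G)\oplus H^0(D)$. At $p_i$ write $s=s(0,y)+xs_1$. The germ of $ts+\sigma s'$ lies in $W_i$ if and only if $(s(0,y),s'+ts_1)$ lies in the variety \eqref{eq:family}. These pairs, together with the jets of $ts+\sigma s'$ in the other frames, define a map $\rho_t$. If $F'$ is the given solution, then $\rho_0$ is transversal at $(s_0,F')$ to the product of the $(y^{e_i})\times W_i'$ and the further conditions.

Let $(y^e)\times W''$ be any other limit stratum for $W_i$, or a limit stratum for a component of $B_i$. For dimension reasons it does not contain $(y^{e_i})\times W_i'$. So either $e>e_i$, or $W''\cap W_i'$ is a union of proper subconditions of $W_i'$, which $F'$ avoids. In both cases our point does not lie on this stratum. Now apply Lemma \ref{lem:persist}.
\end{proof}

One condition can be saved by letting a singular point leave the curve, as in the differential Horace lemma of Alexander and Hirschowitz \cite{AH00}.

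\begin{lemma}\label{lem:gain}
Let $W=W(S)$ and $m=\mt(S)$. There are an integer $e$ and a condition $W'\ni x^{m-1}$ with $e+\codim W'=\tau'(S)+1$ which may be used as trace and residue of $W$ in Lemma \ref{lem:horace}. The resulting singular point lies in a free frame off $G$.
\end{lemma}

\begin{proof}
To put the singular point at $(u,0)$, replace \eqref{eq:family} by
\[
X_t=\{(u,g,f)\in\C\times A\times M\mid h:=tg+(x+u)f\in W\}.
\]
Over $u\ne0$ the substitution $f\mapsto f+tg/(x+u)$ trivialises this family. So all limit strata other than $\C\times A\times W$ lie in $\{u=0\}$.

The conormal vectors of $X_t$ are $(\xi_u,\xi_g,\xi_f)=(\xi(f),\,t\xi|_A,\,\xi\circ(x+u))$ with $\xi\in\Lambda(W)_h$. Since $W$ is stable under coordinate changes, $\xi(yh_x)=0$, that is, $\xi(yf)=-\xi_f(yf_x)$. Replacing $\xi$ by $\xi\circ y$ or by $\xi\circ(x+u)$ therefore gives the conormal vectors
\[
\big(-\xi_f(yf_x),\ \xi_g\circ y,\ \xi_f\circ y\big)
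\quad\text{and}\quad
\big(\xi_f(f),\ t\xi_f|_A,\ \xi_f\circ(x+u)\big).
\]
These operations extend to $t=0$. As in Lemma \ref{lem:modular}(a), the limit strata in $\{u=0\}$ are thus modular, and as in Lemma \ref{lem:product} they have the form $0\times(y^e)\times W'$.

Taking $h=x^m$ and $u=t$ shows that $(0,0,x^{m-1})\in X_0$. Since $x^{m-1}\notin W$, a component through this point lies in $\{u=0\}$, and so $e+\codim W'=\codim W-1$. The proof of Lemma \ref{lem:horace} now applies, with $u$ as an additional variable. The strata not contained in $\{u=0\}$ are avoided because $W'\not\subset W$. We also avoid the limit strata of \eqref{eq:family}, which have smaller dimension. This forces $u\ne0$.
\end{proof}

\begin{proposition}\label{prop:bounded}
For each $\tau_0$ there is a constant $C$ such that types with $\tau'(S_i)\le\tau_0$ and $\sum(\tau'(S_i)+1)\le\frac12d^2L^2-Cd$ are carried by a section of $dL$.
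\end{proposition}

\begin{proof}
Lemmas \ref{lem:gain} and \ref{lem:residue}(a) attach to each type a chain of $m=\mt(S_i)$ residues ending with $R$, whose traces add up to $c=\tau'(S_i)+1$. Only finitely many sequences of traces occur, and we treat them one after another. Fix a smooth $G\in|L|$, start in a fixed large degree, and raise the degree by one at a time with Lemma \ref{lem:horace}. In the step to degree $j$ we begin $r_j=\lfloor(jL^2-2g(G))/c\rfloor$ new chains, as long as there are any left. They begin with the condition $R$, at points of $G$ where the current section does not vanish. As $r_j$ increases with $j$, the traces used in this step add up to at most $r_jc$, so \eqref{eq:horace} holds. Before passing to the next sequence of traces we wait $m$ steps. The total loss against $\sum_{j\le d}jL^2$ is $O(d)$.
\end{proof}

\section{Existence Theorem for Small Multiplicities}\label{sec:small}

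\begin{lemma}\label{lem:slice}
For $\eps>0$ there are $\tau_0$ and $C$ with the following property. If $\tau'(S)>\tau_0$, then there is a condition $W\subset W(S)$ of codimension at most $(1+\eps)\tau'(S)$ such that $W+\fa=W$ for an ideal $\fa$ of order at most $C\mt(S)$ and colength at most $C\tau'(S)$.
\end{lemma}

\begin{proof}
Let $f$ be of type $S$. Let $J$ be $(f,f_x,f_y)$ in the analytic case, and the ideal of the weighted resolution cluster of $f$ in the topological case. Then $\codim J\le3\tau'+2$; see \cite[\S1]{Shu04}. For a general coordinate $x$ and an integer $s$ put
\[
\fb=J+\textstyle\sum_{i\ge1}x^i\,(J:x^{si}).
\]
Then $\fb^s\subset J$: a product of $s$ elements $x^{i_\nu}g_\nu$ with $x^{si_\nu}g_\nu\in J$ is divisible by $x^{si_\nu}g_\nu$ for the smallest $i_\nu$. Multiplication by $x$ on $R/J$ has at most $\mt(S)$ Jordan blocks, and a block of size $h$ contributes at most $\lceil h/s\rceil$ to $R/\fb$. So $\codim\fb\le(3\tau'+2)/s+\mt(S)$. As $\mt(S)=O(\sqrt{\tau'})$, we can choose $s$ and $\tau_0$ such that $2\codim\fb+2\le\eps\tau'$. Put $\fa=\fb^{s+1}$. Its order is at most $(s+1)\mt(S)$, and passing to monomial initial ideals gives $\codim\fa\le(s+1)^2\codim\fb$.

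In the analytic case let $W$ be the closure of the orbit of $f$ under the units and the connected group of coordinate changes congruent to the identity modulo $\fb$. The tangent space $(f)+\fb\cdot(f_x,f_y)$ has colength at most $\tau'+2\codim\fb$ and contains $\fa$. The group preserves $\fa$, so all tangent spaces of the orbit contain $\fa$. Hence $W+\fa=W$.

In the topological case let $T$ consist of those points of the resolution cluster which are base points of $\fb$. There are at most $\codim\fb$ of them. Let $I_T$ be the ideal of $T$, weighted with the multiplicities of $f$, and let $W$ be a component of $W(S)\cap I_T$ through $f$. Near $f$ this intersection consists of the germs $f'$ of type $S$ whose cluster still contains $T$. So it has codimension at most $\#T$ in $W(S)$. Each valuation of the cluster of $f'$ is at least as large on $\fb$ as the corresponding valuation for $f$. Thus $\fb^s$ lies in the cluster ideal of $f'$, whose general members have type $S$ and the same cluster. Again $W+\fa=W$.
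\end{proof}

\begin{lemma}\label{lem:spread}
Let $W\subset W(S)$ be a condition with $W+\fa=W$, where $\fa$ has order $n$, and let $k\ge2$. Then $W(S)$ contains a condition of the same codimension as $W$ which has a chain of $2^kn$ residues ending with $R$, with traces $a_0\ge a_1\ge\dots$ such that
\[
(j+1)\,a_j\le\tfrac2k\codim\fa+O_k(n^2).
\]
\end{lemma}

\begin{proof}
We may replace $W$ by a component of a limit of coordinate transforms of $W$, and $\fa$ by the limit of its transforms. After a general linear change and a rescaling of $y$ we may so assume that $\fa$ is generated by $x^n$ and monomials $x^jy^{h_j}$, $j<n$, with $h_0\ge h_1\ge\dots$ and $\sum h_j=\codim\fa$.

Put $b_i=y-x^{2^i}$ and $\Phi=b_0\cdots b_{k-1}$, and substitute $w=\Phi+tx$ for $x$. Since $x\in(w,y^k)$, the transformed ideal contains $w^jx^{l_j}$, where $l_j=\lceil h_j/k\rceil+n$. Its limit for $t\to0$ contains $\fa'=(\Phi^n,\ \Phi^jx^{l_j}\mid j<n)$.

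For an integer $v\ge1$ let $j_i$ be the number of $j$ with $l_j>2^iv$. We have $y^{v+n}\in(b_i^n,x^{2^iv})$, and hence $(\Phi/b_i)^nb_i^{j_i}y^{v+n}\in\fa'$. The germs $\Phi/b_i$ have no common factor, so the ideal generated by their $n$-th powers contains $y^{cn}$ for some $c=c(k)$. It follows that $y^{v+n+cn}\prod_ib_i^{j_i}\in\fa'$.

Now let $y\mapsto ty$ and $t\to0$. The limit $\fa''$ contains $x^{2^kn}$ and $x^uy^{v+n+cn}$, where $u=\sum2^ij_i$. Moreover,
\[
uv=\sum_j\ \sum_{i:\,2^iv<l_j}2^iv\le2\sum_jl_j=:\lambda\le\tfrac2k\codim\fa+2n(n+1).
\]
Given $j$, the choice $v=\lfloor\lambda/(j+1)\rfloor+1$ makes $u\le j$. Take the residues of Lemma \ref{lem:residue}(b). By Lemma \ref{lem:residue}(c) the $j$-th one contains $\fa'':x^j$. So $a_j\le v+n+cn$, and the last residue is $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
By Remark \ref{rem:reduce} we may take $D=dL$. Choose $\eps$ small, take $\tau_0$ from Lemma \ref{lem:slice}, and put $\zeta=\eps^3/8$. Then choose $k$ large and finally $\eta$ small.

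\step{Step 1.} \emph{Batches.}
Apply Lemmas \ref{lem:slice} and \ref{lem:spread} to each type with $\tau'>\tau_0$. Each resulting condition of codimension greater than $\zeta d^2$ forms a batch by itself. The others are collected into batches of total codimension at most $2\zeta d^2$, in such a way that there are $O(1/\zeta)$ batches in all. We extend all chains by zero traces to a common length $n=O_{\eps,k}(\eta d)$. For a given batch let $a_j$ be the sum of the $j$-th traces. Then $a_0\ge a_1\ge\dots$ and
\begin{equation}\label{eq:spread}
(j+1)\,a_j\le2\zeta d^2.
\end{equation}
For batches of the first kind this follows from Lemma \ref{lem:spread}, and for the others from monotonicity.

\step{Step 2.} \emph{Adding one batch.}
Suppose that a solution for the previous conditions is given in degree $d_n\ge\eps d$. For $j=n-1,\dots,0$ let $\gamma_j$ be the least positive integer with
\[
\gamma_j\,(d_{j+1}L-K_\Sigma).L\ge a_j+2
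\]
and, if $j<n-1$, with $\gamma_j\ge\gamma_{j+1}$. Put $d_j=d_{j+1}+\gamma_j$. We apply Lemma \ref{lem:horace} successively with smooth curves $G_j\in|\gamma_jL|$. The first curve and the frames along it are general. Each later $G_j$ is a small general deformation of $G_{j+1}+G'$, where $G'\in|(\gamma_j-\gamma_{j+1})L|$ avoids all frames. A small motion then puts the frames of the batch along $G_j$. We obtain a general solution in degree $d_0$.

\step{Step 3.} \emph{The degree.}
Given $j$, let $i\ge j$ be maximal with $\gamma_i=\gamma_j$. Then $\gamma_j\le(1+\eps)a_i/(d_{i+1}L^2)+2$. By \eqref{eq:spread},
\[
d_j-d_{i+1}\le(i+1)\gamma_j\le4\zeta d/\eps+2n\le\eps d_{i+1}.
\]
Since $a_i\le a_j$, we get
\[
\tfrac12(d_j^2-d_{j+1}^2)L^2\le\gamma_jd_jL^2\le(1+\eps)^2a_j+2d_jL^2 .
\]
We start with the types with $\tau'\le\tau_0$, in the least degree $\ge\eps d$ allowed by Proposition \ref{prop:bounded}, and add all batches. There are at most $\eps d$ steps, so the final degree $d'$ satisfies
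\[
\tfrac12d'^2L^2\le(1+\eps)^3\alpha d^2L^2+O(\eps d^2+\eps dd').
\]
Hence $d'\le d$ for small $\eps$. Lemma \ref{lem:basic}(a) completes the proof.
\end{proof}

\section{A Normal Form for Large Singularities}\label{sec:normal}

From now on all types are topological. We call $S^*$ a \emph{degeneration} of $S$ if $W(S^*)\subset W(S)$. Adding branches is a degeneration. Others may be constructed on a blow up, since a family of curves without exceptional components near a point of the exceptional divisor maps down to a family of germs. For instance, raising the orders of contact between smooth branches $w=\psi_i(z)$ transversal to an exceptional curve $z=0$ is a degeneration: add to the $\psi_i$ a small multiple of a tuple with the original contacts.

\begin{lemma}\label{lem:round}
Suppose that at a smooth point of the exceptional divisor $\{z=0\}$ the strict transform has the Puiseux roots $w=\varphi_i(z)$, $i=1,\dots,\nu$, and let $h_{ij}=\operatorname{ord}(\varphi_i-\varphi_j)$. Replacing this germ by $\nu$ smooth transversal branches with contacts $\lceil h_{ij}\rceil+1$ is a degeneration. It increases $2\delta$ by at most $2\nu^2$.
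\end{lemma}

\begin{proof}
Let the new branches be $w=\psi_i(z)$, with $\psi_i(0)=0$. The monodromy of the $\varphi_i$ is a permutation $\sigma$, say of order $n$, and it preserves the $h_{ij}$. Write $\psi=\sum_{k=0}^{n-1}\psi^{(k)}$, where $\sigma$ acts on $\psi^{(k)}$ by $e^{-2\pi\sqrt{-1}\,k/n}$. Each $\psi^{(k)}$ has contacts at least $\lceil h_{ij}\rceil+1$. Put
\[
\psi^t=\sum_k\Big(\frac{z-t}z\Big)^{k/n}\psi^{(k)}.
\]
This tuple is bounded, with monodromy $\sigma$ around $z=0$ and $\sigma^{-1}$ around $z=t$. So $\prod(w-\psi_i^t)$ is a holomorphic deformation of $\prod(w-\psi_i)$. For $t\ne0$ the contacts at $z=0$ exceed $h_{ij}$. Hence $\psi^t+t'\varphi$ has the original monodromy and contacts for all $t'\ne0$, and the first claim follows. The second holds because $\sum_{i\ne j}h_{ij}$ exceeds the local $2\delta$ by $\nu$ minus the number of branches.
\end{proof}

At a point $p$ of the exceptional divisor choose coordinates in which this divisor is $zw=0$, or is $w=0$ with $z$ general. For coprime $u,u'$, a \emph{$(u,u')$-branch} has an equation $w^{u'}-cz^u+(\text{terms of higher weight})$ with $c\neq0$. If the divisor is $w=0$, we only consider $u\ge u'$.

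\begin{lemma}\label{lem:split}
Consider $\nu$ of the $(u,u')$-branches of the strict transform at $p$, with mutual intersection numbers $\iota_{ij}$. Suppose that their leading forms divide the leading form of no other branch. Let $a,a'$ be coprime with $na>u$ and $na'>u'$, and put $\kappa=\min(au',a'u)$ and $l_{ij}=\lceil\iota_{ij}/(n\kappa)\rceil$. Replace the $\nu$ branches by $n$ sets of $\nu$ $(a,a')$-branches, where each set has its own general value of $c$ and mutual intersection numbers $aa'+\kappa l_{ij}$. This is a degeneration.
\end{lemma}

\begin{proof}
Let $f_i$ be an equation of the union of the $i$-th branches of the $n$ sets, and let $g=w^{u'}-cz^u$ with $c$ general. On each branch of $f_i$ the function $f_j/g^{l_{ij}}$ has order $naa'$. This is at least the conductor exponent $(a-1)(a'-1)+(n-1)aa'$, so $f_j\in(f_i,g^{l_{ij}})$. By symmetry, $f_i$ and $f_j$ agree modulo $g^{l_{ij}}$ up to a unit. Number the branches so that $l_{ij}=\min_{i\le k<j}l_{k,k+1}$, and adjust the units successively. Then $f_i\equiv f_j\bmod g^{l_{ij}}$ for all $i,j$.

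The Newton diagram of $f_i$ lies strictly above that of $g$. So for $t\ne0$ the germs $f_i+tg$ are $(u,u')$-branches, with mutual intersection numbers at least $n\kappa l_{ij}\ge\iota_{ij}$. The deformed germ on $\Sigma$ thus arises from the original type by raising contacts and adding branches.
\end{proof}

\begin{definition}
Let $P\ge3$ and $k\ge1$ be integers, and let $H=P(P+1)k$. A collection of germs is in \emph{$(P,k)$-normal form} if there is a weighted cluster $\Gamma=(\gamma_q)$, with all $\gamma_q\ge P$, such that the following hold.
\begin{enumerate}
\item[(i)] The multiplicity at each $q\in\Gamma$ is $H\gamma_q$.
\item[(ii)] On the blow up of $\Gamma$ all branches are smooth, and they meet the exceptional divisor transversally at smooth points.
\item[(iii)] The branches on each exceptional curve are divided into \emph{blocks} of $H$ branches. A block consists of $P^2$ \emph{packets} of $k$ branches each and of $Pk$ \emph{idle} branches. Two branches meet only if they belong to the same packet.
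\end{enumerate}
The germs of the strict transform at the points of the exceptional divisor are called \emph{tips}. Each tip defines a condition, namely $W(S)$ if it has type $S$, and $\m$ if it is a single branch. The \emph{cost} of the tip is the codimension of this condition.
\end{definition}

The cost of a singular tip is $1+\sum\big(\binom{m_p+1}2-1\big)$, where the sum runs over its infinitely near points of multiplicity $m_p\ge2$. So the cost of any tip is at most $2\delta+1$.

\begin{proposition}\label{prop:normal}
Given $P\ge3$ and $r_0$, put $\eps=1/P$. There is a $k_0$ such that the following holds for all large $\Delta$. Any $r\le r_0$ types $S_i$ with $\sum\mu(S_i)\le\Delta^2$ have degenerations $S_i^*$ which are in $(P,k)$-normal form for some $k\le k_0$ and satisfy, with absolute implied constants,
\begin{enumerate}
\item[(a)] $\sum_q(H\gamma_q)^2+(\text{total cost of the tips})\le\sum\mu(S_i)+O(\eps\Delta^2)$,
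\item[(b)] $\mt(S_i^*)\le\mt(S_i)+O(\eps\Delta)$, and
\item[(c)] each tip has cost at most $\eps^2\Delta^2/H^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
We keep track of $2\delta=\sum m_q(m_q-1)$, summed over all germs. The sum of the multiplicities of the $S_i$ is $O_{r_0}(\Delta)$, so initially $2\delta=\sum\mu(S_i)+O_{r_0}(\Delta)$. Each step below increases $2\delta$ by $O(\eps\Delta^2)$ and the $\mt(S_i)$ by $O(\eps\Delta)$. ``Bounded'' means bounded in terms of $P$ and $r_0$.

\step{Step 1.} \emph{Unramified branches.}
Choose $\eta>0$ small. Blow up the cluster $\Gamma_0$ which consists of the singular points themselves and all infinitely near points of multiplicity at least $\eta\Delta$. Its size is bounded. Call a point of the exceptional divisor \emph{special} if it is a double point of this divisor, or if the strict transform meets the divisor there with multiplicity at least $\eta\Delta$. The number of special points is bounded too.

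The \emph{exit point} of a branch through $p$ is $p$ itself if $p$ is not special, and otherwise the first free point after $p$ on the branch. At an exit point the strict transform meets the exceptional curve with multiplicity $\nu<\eta\Delta$, and these numbers add up to $O_{r_0}(\Delta)$. Apply Lemma \ref{lem:round} at all exit points. This increases $2\delta$ by $O_{r_0}(\eta\Delta^2)$. Every branch at a special point is now a $(u,u')$-branch for some $u,u'$.

\step{Step 2.} \emph{A bounded number of satellite points.}
Choose an integer $b$ which is large in terms of $\eta$. Consider the branches at a special point which share an exit point and have $u+u'>b$. Put $n_0=\lceil(u+u')/b\rceil$, and apply Lemma \ref{lem:split} to them with
\[
n\cdot(a,a')=n_0\cdot\big(\lfloor u/n_0\rfloor+1,\ \lfloor u'/n_0\rfloor+1\big).
\]
Then $a,a'\le b+1$. At a special point $p$ put $\nu_p=\sum(u+u')$ and $m_p=\sum\min(u,u')$, summed over its branches. Before the splitting we have $m_p<\eta\Delta$ and $\sum_p\nu_p=O_{r_0}(\Delta)$. Both $m_p$ and $\nu_p$ grow by at most $4\nu_p/b$. So the multiplicities on $\Gamma_0$ grow by $O_{\eta,r_0}(\Delta/b)$.

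The local $2\delta$ at $p$ consists of a part determined by the Newton diagram, which is at most $m_p\nu_p$, and of the contacts beyond the exit divisors. For each pair $i,j$ the splitting increases the total contact by at most $uu'+n\kappa\le2n^2aa'$. These increases add up to at most twice the new value of $m_p\nu_p$. So $2\delta$ grows by $O_{r_0}(\eta\Delta^2)+O_{\eta,r_0}(\Delta^2/b)$.

There is now a cluster $\Gamma_1\supset\Gamma_0$ of bounded size for which (ii) holds. The multiple points beyond $\Gamma_1$ are all free; we call them \emph{outer} points. The \emph{mass} of a set of outer points is $\sum m_q^2$. The total mass is $O(\Delta^2)$.

\step{Step 3.} \emph{No expensive tips.}
Put $\lambda=P^4(P+1)$. In Step 4 we shall need a positive integer $\theta$ such that
\begin{equation}\label{eq:gap}
\text{the outer points with }\theta<m_q\le\lambda\theta\text{ have mass at most }\eps\Delta^2/\lambda^2.
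\end{equation}
By the pigeonhole principle such a $\theta$ always exists below some bound $\theta_0(P)$. Put $k_0=P\theta_0$, $H_0=P(P+1)k_0$ and $\zeta=\eps^2/(2H_0^3)$. For an outer point $q$ let $w(q)$ be the local $2\delta$ at $q$. We arrange that $w(q)\le\zeta\Delta^2$ whenever $m_q\le\theta_0$.

The number of pairwise incomparable outer points with $w(q)>\zeta\Delta^2$ is at most some $n_1=O(1/\zeta)$. Fix $n>\theta_0$ large compared with $1/\zeta$. Choose a bounded $\theta_1\ge\theta_0$ such that the outer points with $\theta_1<m_q\le nn_1\theta_1/\eps$ have mass at most $\eps\Delta^2/(nn_1)^2$. At each minimal outer point $q$ with $m_q\le\theta_1$ and $w(q)>\zeta\Delta^2$, apply Lemma \ref{lem:split} to all branches, with this $n$ and $u=u'=a=a'=1$. Then $q$ gets multiplicity greater than $\theta_0$, and its successors have $w\le w(q)/n+\theta_1^2\le\zeta\Delta^2$.

The local $2\delta$ at $q$ and the multiplicities on $\Gamma_1$ grow by bounded amounts. The multiplicities of the outer points preceding the points $q$ exceed $\theta_1$ and grow by at most $nn_1\theta_1$. By the choice of $\theta_1$, their mass grows by $O(\eps\Delta^2)$.

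\step{Step 4.} \emph{Blocks.}
Choose $\theta\le\theta_0$ with \eqref{eq:gap}. Put $k=P\theta$ and $\Theta=PH$, so that $\lambda\theta=P\Theta$. Add $\Theta$ general transversal branches on each exceptional curve of $\Gamma_1$. Call an outer point \emph{heavy} if $m_q>\Theta$. A \emph{twig} is the set of branches through a free point of multiplicity at most $\Theta$ which lies on an exceptional curve of $\Gamma_1$ or on that of a heavy point.

Go through these curves, starting with those of $\Gamma_1$ and passing from each heavy point to its successors. If the twigs on the curve have at least $\Theta$ branches in total, collect them into \emph{groups} of between $\Theta$ and $3\Theta$ branches. Otherwise the curve contains a heavy point, and we move the twigs onto the exceptional curve of that point. This only raises contacts. Each heavy multiplicity grows by less than $\Theta$, and its square by at most $3\Theta m_q$. By \eqref{eq:gap} the sum of these increases is $O(\eps\Delta^2)$.

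In each group let $l$ be the greatest length of a chain of points of multiplicity greater than $\theta$ inside one of its twigs. Raise all contacts within the group, measured from its exceptional curve, to at least $l$. The group then runs through a common chain of $l$ points, after which at most $\theta$ branches pass through any one point. This increases $2\delta$ by at most $9\Theta^2l\le9\lambda^2\cdot l\theta^2$. By \eqref{eq:gap} the total increase is at most $9\eps\Delta^2$.

Let $\Gamma$ consist of $\Gamma_1$, the heavy points and these chains. The tips have at most $\theta$ branches, so (c) holds by Step 3. Distribute the tips of each group into packets, each but the last with at least $k-\theta$ branches. Add general branches to complete the packets and blocks. A group of $\sigma\ge\Theta$ branches grows to at most $\frac{P+1}{P-1}\sigma+H\le(1+4\eps)\sigma$ branches. The multiplicities on $\Gamma$ are non-negative integral combinations of the sizes of the groups. Hence they grow by a factor of at most $1+4\eps$, they become multiples of $H$, and they are at least $PH$. Since the number of tips is $O_{r_0}(\Delta)$, (a) and (b) follow.
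\end{proof}

\section{The Vanishing Theorem}\label{sec:van}

The next result extends the vanishing theorem of \cite{KT02} to infinitely near points, and we prove it in the same way. The estimates for $B^2$ go back to Xu \cite{Xu94} and Ein and Lazarsfeld \cite{EL93}. In the plane, an estimate with the factor $\frac12$ for infinitely near points is due to Shustin \cite{Shu04}.

\begin{proposition}\label{prop:curves}
Let $\eps>0$ be small and $n\gg0$. Let $\Gamma=\Gamma'\sqcup\Gamma''$ be a consistent weighted cluster on $\Sigma$, very general among those with the same proximities, where $\Gamma''$ consists of ordinary points without successors. Suppose that $\gamma_q\ge1/\eps$ on $\Gamma$, that $\gamma_q\le\eps^3n/9$ on $\Gamma''$, and that
\[
n^2L^2\ge(1+\sqrt\eps)\Big(2\sum_{\Gamma'}\gamma_q^2+\sum_{\Gamma''}\gamma_q^2\Big),
\qquad nL.B\ge(1+\sqrt\eps)\gamma_q
\]
for all fibres $B$ and all $q\in\Gamma'$. Then $H^1(\kj_\Gamma((n-1)L))=0$, and $|nL-Z|$ is base point free on $X$. Its general member is smooth, irreducible and transversal to the exceptional divisor.
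\end{proposition}

\begin{proof}
Let $B\subset\Sigma$ be an irreducible curve through some point of $\Gamma$, with multiplicities $b_q$. Put $N'=\sum_{\Gamma'}b_q^2$ and $N''=\sum_{\Gamma''}b_q^2$.

\step{Step 1.} \emph{We have $B^2\ge\frac12N'+N''$ if $N'\ge2$, and $B^2\ge N''-\sqrt{N''}$ in any case.}
If $B$ passes only through ordinary points of $\Gamma$, this follows from the inequality $B^2\ge\sum b_q^2-\min\{b_q\mid b_q\ne0\}$ of \cite[\S3]{KT02}. Otherwise let $q$ be a maximal free point of $\Gamma$ on $B$ which is not an ordinary point. Let $q'$ be its predecessor, with exceptional curve $w=0$, and let $z$ be a general second coordinate at $q$.

The Hilbert scheme has only countably many components and $\Gamma$ is very general, so the strict transform of $B$ deforms with $\Gamma$. Moving only $q$ and its successors gives a different irreducible curve. Hence $B^2\ge N'+N''-\sum_{p\ge q}b_p^2$. The points $p>q$ of $\Gamma$ on $B$ are satellite, so their valuations are monomial in $z,w$. The equation of the strict transform at $q$ contains $w^{b_q}$ and $z^\nu$ for some $\nu\le b_{q'}$. These two monomials thus lie in the ideal of the weighted cluster $(b_p)_{p\ge q}$, whose multiplicity is $\sum_{p\ge q}b_p^2$. So this sum is at most $b_q\nu\le b_{q'}^2$, and therefore at most $\frac12N'$.

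\step{Step 2.} \emph{We have $nL.B\ge(1+3\eps)\sum\gamma_qb_q$.}
If $N'\ge2$ or $N''\ge9/\eps^2$, then $(1+\eps)B^2\ge\frac12N'+N''$ by Step 1. The claim follows from the Hodge Index Theorem and the Cauchy--Schwarz inequality. Otherwise $\sum\gamma_qb_q\le\gamma+\eps n$, where $\gamma$ is the largest weight on $\Gamma'$, or $0$ if $\Gamma'$ is empty. If $B^2=0$, then $B$ is a fibre and $nL.B\ge(1+\sqrt\eps)\gamma$. If $B^2>0$, then $nL.B\ge\sqrt2\,\gamma$ by the Hodge Index Theorem. As $n\le nL.B$, the claim follows in both cases.

\step{Step 3.} \emph{Vanishing.}
We may assume that $\eps$ is rational. By Step 2 and the consistency of $\Gamma$, the $\mathbb Q$-divisor $(n-1)L-K_\Sigma-(1+\eps)Z$ is nef. It has positive square. The Kawamata--Viehweg Vanishing Theorem gives $H^1(X,(n-1)L-Z')=0$ for $Z'=\lfloor(1+\eps)Z\rfloor-\sum E_q$. We have $Z'\ge Z$ because $\eps\gamma_q\ge1$. So $\pi_*\ko_X(-Z')$ is a subsheaf of finite colength in $\kj_\Gamma$, and $H^1(\kj_\Gamma((n-1)L))=0$. By regularity $\kj_\Gamma(nL)$ is globally generated. Thus $nL-Z$ is base point free and big, and Bertini's Theorem applies.
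\end{proof}

\section{Existence Theorem for Arbitrary Topological Types}\label{sec:main}

\begin{proposition}\label{prop:large}
For $0<\alpha<\frac12$ there is an $\eta_0>0$, and for each $r_0$ there is an $s_0$, such that the following holds for $d\gg0$. Let $S_i$ be at most $r_0$ types with $\mt(S_i)\le\alpha\,dL.B$ for all fibres $B$. Let $s_j$ be any number of integers with $s_0\le s_j\le\eta_0d$, and suppose that
\[
\textstyle\sum\mu(S_i)+\frac12\sum s_j^2\le\alpha d^2L^2 .
\]
Then the conditions $W(S_i)$ and $\m^{s_j}$ have a general solution in $dL$, in suitable frames.
\end{proposition}

\noindent\textbf{Idea of the proof.}
We add $H$ curves, each of which has the multiplicities $\gamma_q$ on the cluster of the normal form. Each branch of these curves produces the tips of one block, one after another. The order of the tips is chosen at random, so that all curves receive nearly the same total trace.

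\begin{proof}
Put $\Delta=d\sqrt{L^2}$, fix $\beta$ with $\sqrt{2\alpha}<\beta<1$, and choose $\eps=1/P$ small in terms of $\alpha,\beta,L$.

\step{Step 1.} \emph{Preparation.}
Apply Proposition \ref{prop:normal} to the $S_i$, and call the cluster $\Gamma'$. Put $s_0=P^2(P+1)k_0$, and round each $s_j$ up to a multiple of $H$. Ordinary points of these multiplicities are in normal form, with a cluster $\Gamma''$. Put $\Gamma=\Gamma'\sqcup\Gamma''$, let $T_0$ be the total cost of all tips, and define
\[
U=(1+\sqrt\eps)H^2\Big(2\sum_{\Gamma'}\gamma_q^2+\sum_{\Gamma''}\gamma_q^2\Big),
\qquad T=\tfrac12(\beta^2\Delta^2-U).
\]
By Proposition \ref{prop:normal}(a) we have $U+2T_0\le(2\alpha+O(\sqrt\eps))\Delta^2$. So $T\ge T_0+4\eps\Delta^2$.

\step{Step 2.} \emph{The curves.}
The function $\phi(s)=\sqrt{Us^2+2Ts}$ is concave, $\phi(1)=\beta\Delta$, and on $(0,1]$
\[
\phi\phi'=Us+T,\qquad\phi'\ge\sqrt U,\qquad\phi'\ge\tfrac12\beta\Delta .
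\]
For $p=1,\dots,P$ put $n_p=\lceil\phi'(p/P)/(H\sqrt{L^2})\rceil$. Then $H^2n_p^2L^2\ge U$ and $Hn_p\ge\frac12\beta d$, where $\frac12\beta>\alpha$. Place $\Gamma$ in very general position. In view of Proposition \ref{prop:normal}(b), and for $\eta_0$ small in terms of $\eps$, Proposition \ref{prop:curves} applies to each $n_p$. So we get smooth irreducible curves $G_p\in|n_pL-Z|$. Such a curve meets each exceptional curve in as many points as there are blocks on it. We assign one of these points to each block, with a frame in which $G_p$ is $x=0$ and the exceptional curve is $y=0$.

\step{Step 3.} \emph{The schedule.}
There will be $H$ steps, divided into $P$ phases of $(P+1)k$ steps. Phase $p$ uses the curve $G_p$. For each tip with $\nu$ branches fix a chain of $\nu$ residues of its condition which ends with $R$, as in Lemma \ref{lem:residue}(a). The tip will occupy $\nu$ consecutive steps, and its traces add up to its cost.

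For each block choose, independently and uniformly, an ordering of its packets and a number $u\in\{0,\dots,k-1\}$. In each phase the block treats $u$ idle branches, then the tips of its next $P$ packets, and then $k-u$ idle branches. A given trace of a given packet falls into a given step with probability at most $1/(P^2k)=(1+\eps)/H$. Let $e(j)$ be the sum of the traces of all packets in step $j$. Its mean is at most $(1+\eps)T_0/H$. By Proposition \ref{prop:normal}(c) a block contributes at most $\eps^2\Delta^2/H^2$, so the variances of the $e(j)$ add up to at most $\eps^2\Delta^2T_0/H^2\le(\eps\Delta^2/H)^2$. Hence there is a choice with $e(j)\le(T_0+2\eps\Delta^2)/H$ for all $j$. Idle branches add at most one for each block, and there are at most $\sum\gamma_q\le\eps\Delta^2/H$ blocks. So in each step the total trace is at most
\begin{equation}\label{eq:load}
(T-\eps\Delta^2)/H .
\end{equation}

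\step{Step 4.} \emph{The construction.}
Start with a general section of $D_0=d_0L$ on $X$, where $d_0=\lceil\phi(1/P)/\sqrt{L^2}\rceil$. For $j$ in phase $p$ put $D_j=D_{j-1}+G_p=d_jL-jZ$. By concavity, $d_{j-1}\sqrt{L^2}\ge\phi(p/P)$. Since $j\le pH/P$,
\[
(D_{j-1}-K_X).G_p\ge\frac{(\phi\phi')(p/P)}H-j\sum\gamma_q^2-O(d)\ge\frac TH-O(d).
\]
By \eqref{eq:load}, Lemma \ref{lem:horace} applies in each step.

By generality, a completed tip has the right type and is transversal to its exceptional curve $E$. We then move its frame slightly along $E$. All $\nu$ zeros of the section on $E$ move with it. So the section no longer vanishes at the point of the block, and the next chain can begin there. At the start of a phase we choose $G_p$ general. It then avoids the completed tips, and the section does not vanish at its points on the exceptional divisor.

We end with a section $F$ of $d_HL-HZ$. By concavity,
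\[
d_H\sqrt{L^2}\le\phi(1/P)+\phi(1)+O(H)\le(1+\sqrt\eps)\beta\Delta+O(H),
\]
so $d_H<d$.

\step{Step 5.} \emph{Return to $\Sigma$.}
On an exceptional curve on which $F$ does not vanish identically, the tips account for all zeros of $F$. So $F$ does not vanish identically on the neighbouring exceptional curves either, and hence on none. Therefore $F$, viewed on $\Sigma$, has singular points of the types $S_i^*$ and the prescribed ordinary points.

The space $H^0(X,D_H)$ is transversal to the conditions of the tips. So the germs in $\kj_{H\Gamma}$ near those of $F$ which satisfy these conditions form a manifold inside the equisingular strata. Its tangent space and $H^0(X,D_H)$ together span the stalks of $\kj_{H\Gamma}$. Moreover, $H^1(X,D_H)=0$ implies that $H^0(\Sigma,d_HL)$ maps onto $\ko_\Sigma/\kj_{H\Gamma}$. Thus $F$ is a solution on $\Sigma$, and we conclude with Lemma \ref{lem:basic}(b) and (a).
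\end{proof}

The remaining singular points are glued into the ordinary ones as in \cite[\S5]{KT02}, a method which goes back to Viro and Shustin. We need the following result of Shustin and Westenberger \cite{SW04}: \emph{for a fixed simple type $S$ there are T-smooth plane curves of degree $s$ with $s^2/(2\mu(S))-O(s)$ singular points of type $S$.} In the plane, T-smoothness means that the curve carries these points.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Remark \ref{rem:reduce} we may take $D=dL$. Choose $\alpha'<\frac12$ and $2<\sigma<3$ with $\frac12\sigma\alpha<\alpha'$. Take $\eta_0$ from Proposition \ref{prop:large} for $\alpha'$. Call a type \emph{large} if $\mu>\eta_0^2d^2/3$. There are at most $r_0=3L^2/\eta_0^2$ large types, and we let $s_0$ be the corresponding constant.

\step{Step 1.} \emph{Plane models.}
Proposition \ref{prop:large}, applied to $\PP^2$ and a single type, gives a $\mu_0\ge s_0^2$ such that each type with $\mu\ge\mu_0$ is carried by a plane curve of degree $s-1$, where $s=\lfloor\sqrt{\sigma\mu}\rfloor$. If the type is not large, then $s_0\le s\le\eta_0d$.

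There are only finitely many types $S$ with $\mu<\mu_0$. For each of them there are an $s\ge s_0$ and a plane curve of degree $s-1$ which carries at least $s^2/(\sigma\mu(S))$ points of type $S$. For simple types this is the result just quoted. For the others it follows from Proposition \ref{prop:bounded}, since $\tau'+1\le\mu$.

So all types which are not large can be distributed over polynomials $p_j^0$ of degrees less than $s_j$ which carry them in the affine plane, where $\frac12\sum s_j^2$ is at most $\frac12\sigma$ times their total Milnor number, plus a constant. Surplus singular points of the $p_j^0$ are ignored. Proposition \ref{prop:large} gives a general solution $F$ for the large types and the ideals $\m^{s_j}$.

\step{Step 2.} \emph{Gluing.}
The sections near $F$ which have the large types at the same points form a manifold $V$. The jet map $V\to\bigoplus R/\m^{s_j}$ is a submersion which sends $F$ to $0$. Fix a local section of it through $F$. For polynomials $p_j$ near $p_j^0$ and small $t$ we so obtain a member of $V$ with the jets $t^{2s_j-1}p_j(x/t^2,y/t^2)$. Its germ $F_j$ in the $j$-th frame satisfies
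\[
t^{1-2s_j}F_j(t^2x,t^2y)=p_j(x,y)+O(t),
\]
and the left-hand side is holomorphic in all variables, including $t$. For $t=0$ this family, with the $p_j$ as parameters, is transversal to the equisingular strata at the chosen singular points of the $p_j^0$, in free frames. By the Implicit Function Theorem it meets these strata transversally for small $t\ne0$ as well. The corresponding member of $V$ carries all the $S_i$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The plane}
There are no fibres in $\PP^2$. So for $\eps>0$ and $d\ge d(\eps)$ the single inequality
\[
\textstyle\sum\mu(S_i)\le(\frac12-\eps)\,d^2
\]
guarantees an irreducible curve of degree $d$ with exactly the given topological singularities, in a T-smooth family. In particular, each topological type occurs in degree at most $(\sqrt2+o(1))\sqrt\mu$, compared with $3\sqrt\mu-1$ in \cite{Shu04}.

The number $\eps$ cannot be omitted. Two ordinary points of multiplicity $\lfloor d/2\rfloor+1$ have total Milnor number at most $\frac12d^2$, but any curve of degree $d$ with two such points contains the line through them. These points have $\sum\tau'=\frac14d^2+O(d)$, so Theorem \ref{thm:small} needs some bound on the multiplicities.

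\subsection{Other surfaces}
A surface of Picard number one has no fibres either. On such a surface of degree $n$ in $\PP^3$, the condition for curves cut out by surfaces of degree $d\gg0$ is $\sum\mu(S_i)\le(\frac12-\eps)nd^2$. On a product of two curves with Picard number two, consider large bidegrees $(a,b)$ with $a/b$ and $b/a$ bounded. There the conditions are $\sum\mu(S_i)\le(1-\eps)ab$ and $\mt(S_i)\le\frac{1-\eps}2\min(a,b)$.

\subsection{Sharpness}
On any surface T-smoothness forces $\sum\tau'(S_i)\le\dim|D|=\frac12D^2+O(\sqrt{D^2})$. A single point of type $A_k$ has $\tau'=\mu=k$. Hence neither theorem holds for any $\alpha>\frac12$. More precisely, whenever $r=o(D^2)$ and all multiplicities are $o(\sqrt{D^2})$, the sufficient condition of Theorem \ref{thm:small} agrees asymptotically with this necessary one.

We have not decided whether \eqref{eq:mu} can be replaced by $\sum\mu(S_i)\le\frac12D^2-O(\sqrt{D^2})$, or whether Theorem \ref{thm:main} holds for analytic types of large multiplicity. Condition \eqref{eq:fibre} is stronger, by a factor of about two, than the bound $\mt(S_i)\le D.B$ which is necessary for points on an irreducible fibre.

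\end{document}
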